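\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\gen}{gen}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{The rank of random triangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

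\begin{document}

\begin{abstract}
How many elements are needed to generate a random group? In the triangular model with $n$ generators and density $1/3<d<1/2$, the group is typically hyperbolic with property (T). We show that its rank is $n^{2-3d}$, up to a factor of $O(\log^2 n)$. The lower bound holds for all subgroups of finite index as well.

Our main tool is a Nielsen reduction in hyperbolic spaces whose loss is logarithmic in the number of generators. It also proves a conjecture of Gromov: If every non-trivial element of a group moves every point of a $\delta$-hyperbolic space by at least $C\delta\log r$, where $r\geq 2$ and $C$ is an absolute constant, then all its $r$-generated subgroups are free.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Gromov \cite{Gro93} introduced the density model of random groups in order to ask what a typical finitely presented group looks like. We work with its triangular version $\cM(n,d)$, due to \.Zuk \cite{Zuk03}, where $n\in\mathbb N$ and $0<d<1$. A group $\Gamma\sim\cM(n,d)$ is given by a presentation $\langle S|R\rangle$, where $|S|=n$ and $R$ consists of $m=\lfloor(2n-1)^{3d}\rfloor$ independent, uniformly random, cyclically reduced words of length $3$. The density $d$ is fixed and $n\to\infty$. Asymptotically almost surely (a.a.s.), $\Gamma$ is free if $d<1/3$, it is an infinite hyperbolic group with property (T) if $1/3<d<1/2$, and it is finite if $d>1/2$ \cite{Zuk03,Oll05,KK13,ALS15}.

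The \emph{rank} of a group is the least size of a generating set. Finding the rank of a random group is one of the problems in Ollivier's survey \cite[Part IV]{Oll05}. Earlier work on it concerns models in which $n$ is fixed and the relators are long. Arzhantseva and Ol'shanskii \cite{AO96} proved that, with boundedly many relators, all subgroups generated by fewer than $n$ elements are free, so that the rank is $n$. Tsai \cite{Tsa22} extended this to densities $d<1/(120n^2\ln 2n)$. At a fixed positive density the rank is smaller than $n$ once $n$ is large \cite{KS08}, and Tsai \cite{Tsa23} found the density at which a given number of the \emph{defining} generators begin to generate the group.

A lower bound on the rank has to deal with all generating sets, whose elements may be arbitrarily long words chosen after the relators are revealed. In the triangular model above density $1/3$, we are not aware of an earlier lower bound that grows as a power of $n$. We determine the exponent throughout this range.

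\begin{thm}\label{thm:rank}
Let $1/3<d<1/2$ and $\Gamma\sim\cM(n,d)$. There is $c=c(d)>0$ such that a.a.s.
\[
c\cdot\frac{n^{2-3d}}{\log^2 n}\ \leq\ \rank(\Gamma)\ \leq\ 33\,n^{2-3d}.
\]
Moreover, a.a.s.\ the lower bound holds for every finite index subgroup of $\Gamma$.
\end{thm}

In particular, the rank is larger than $\sqrt n$ at every density below the collapse. We do not determine the correct power of $\log n$.

To reach the right exponent, we have to shorten a generating set of polynomial size while losing only $n^{o(1)}$ per generator. This is related to an older problem. Suppose that a group acts on a $\delta$-hyperbolic space, and that every non-trivial element moves every point by at least $L\delta$. Gromov \cite[5.3.A]{Gro87} stated that all subgroups of rank at most $r$ are then free, for some $r$ which is exponential in $L$. He later pointed out that the argument gives only $r$ of order $L/\log L$, and left the exponential bound as a conjecture \cite[Section 2.4]{Gro09}. Other proofs that $r$ tends to infinity with $L$ are due to Kapovich--Weidmann \cite{KW03}, Arzhantseva \cite{Arz06} and Avramidi--Delzant \cite{AD23}. Belolipetsky \cite{Bel13} and Belolipetsky--D\'oria \cite{BD20} verified the conjecture for certain families of hyperbolic $3$-manifolds. The shortening procedure behind Theorem \ref{thm:rank} proves it in general.

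\begin{thm}\label{thm:free}
Let $G$ act by isometries on a $\delta$-hyperbolic geodesic space,\footnote{Our convention for $\delta$ is given in Section \ref{sec:hyp}. Other conventions change the bound by an absolute factor.} and let $r\geq1$. Assume that every non-trivial element of $G$ moves every point by more than $(16\lceil\log_2 r\rceil+160)\delta$. Then, every subgroup of $G$ generated by $r$ elements is free.
\end{thm}

\begin{rem}
It follows that the fundamental group of a closed manifold of dimension at least $2$ and curvature at most $-1$ has rank at least exponential in the systole, with constants independent of the dimension. The order $\log r$ is optimal, as there are closed hyperbolic surfaces of arbitrarily large genus $g$ with systole $\Omega(\log g)$ \cite{BS94}.
\end{rem}

\subsection*{Proof ideas}

\subsubsection*{On the rank}
The upper bound is a percolation argument: once two letters of a relator lie in a subgroup, so does the third. For the lower bound, suppose that $\Gamma$ is generated by $r$ elements. We kill these elements a few at a time, in such a way that each quotient retains the properties of a random group that we use.
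\begin{itemize}
\item For $A\subseteq S$, let $\Gamma_A=\Gamma/\ncl{A}$. A relator with exactly one letter in $A$ identifies its other two letters, up to inversion. When $|A|\ll n^{2-3d}$ these identifications are subcritical. After a moderate enlargement of $A$, the group $\Gamma_A$ again has a locally sparse triangular presentation. So it is non-trivial and $\delta$-hyperbolic, with $\delta$ depending only on $d$.
\item Given a generating tuple of $\Gamma_A$, Nielsen moves produce $k\geq1$ members which, up to conjugation, can all be written using $O(k\log n)$ letters of $S$. Adding these letters to $A$ shortens the tuple by $k$.
\item After $O(r\log n)$ such letters the quotient is trivial. A first moment computation shows that the first item remains valid for any $cn^{2-3d}/\log n$ adaptively chosen letters, and this bounds $r$ from below.
\end{itemize}

\subsubsection*{On Nielsen reduction}
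As in \cite{AO96,Whi02,Sou08}, we represent a generating tuple by a graph of nearly minimal length. Its long edges generate freely, provided that the clusters formed by the other edges lift to quasiconvex sets. Bounding the quasiconvexity constant by the size of a cluster loses a factor of $r$. We use instead that a path with at most $V$ points in each ball of radius $C\log V$ is $O(\log V)$-quasiconvex, however long it is (Lemma \ref{lem:chain}). The required bound on the number of points in a ball holds if we work in a free factor of least rank containing an element of small displacement.

\subsection*{Outline}
Section \ref{sec:prelims} contains the background on hyperbolic spaces and on sparse presentations. Section \ref{sec:random} contains all the probabilistic arguments, including the upper bound on the rank. The Nielsen reduction is proved in Section \ref{sec:nielsen}. We deduce Theorem \ref{thm:rank} in Section \ref{sec:lower} and Theorem \ref{thm:free} in Section \ref{sec:free}.

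\section{\textbf{Hyperbolic spaces and sparse presentations}}\label{sec:prelims}

\subsection{Hyperbolic spaces}\label{sec:hyp}
Let $X$ be a geodesic metric space. We write $|x-y|$ for the distance, $[x,y]$ for a geodesic, and
\[
(x|y)_o=\tfrac12\big(|o-x|+|o-y|-|x-y|\big)
\]
for the Gromov product. The product is $1$-Lipschitz in $x$ and in $y$, it is at most the distance from $o$ to $[x,y]$, and $(x|y)_o+(o|y)_x=|o-x|$. For $\delta>0$, we say that $X$ is \emph{$\delta$-hyperbolic} if both of the following hold.
\begin{itemize}
\item Each side of a geodesic triangle lies in the closed $\delta$-neighborhood of the other two.
\item $(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta$ for all $o,x,y,z\in X$.
\end{itemize}
Each condition implies the other after multiplying $\delta$ by an absolute constant \cite[III.H.1]{BH99}. By rescaling the metric we may assume that $\delta=1$.

\begin{fact}\label{fact:hyp}
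Let $X$ be $1$-hyperbolic, $k\geq1$, and $o,x_0,\dots,x_k\in X$.
\begin{enumerate}
\item $(x_0|x_k)_o\geq\min_i(x_i|x_{i+1})_o-\lceil\log_2k\rceil$.
\item If $|x_i-x_{i+1}|\geq L>6$ and $(x_{i-1}|x_{i+1})_{x_i}\leq2$ for all $i$, then $|x_0-x_k|\geq k(L-6)$.
\item A finite group acting on $X$ by isometries has an orbit of diameter at most $5$.
\end{enumerate}
\end{fact}

The first clause follows by bisection. For the second, one shows inductively that $(x_0|x_{i+1})_{x_i}\leq3$: the previous case gives $(x_0|x_{i-1})_{x_i}\geq L-3>3$, and the four point inequality at $x_i$ does the rest. The third follows from \cite[Lemma III.$\Gamma$.3.3]{BH99}.

\subsection{Sparse triangular presentations}
A \emph{triangular presentation} $\langle U|\cR\rangle$ consists of a finite non-empty set $U$ and a finite family $\cR$ of words of length $3$ in $U^{\pm1}$, not necessarily reduced. For a family $T$ of words, $\gen(T)$ is the set of generators occurring in $T$. If a word $w$ represents the identity, then $\Area(w)$ is the least number of conjugates of relators and their inverses whose product is freely equal to $w$.

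We use Gromov's local-to-global principle. It is important for us that its constants do not depend on the number of generators or relators.

\begin{fact}[\cite{Gro87,Pap96}, see also {\cite[Theorem 60]{Oll05}} and {\cite[III.H.2.9]{BH99}}]\label{fact:local_global}
For every $\kappa>0$ there are positive integers $N_0,C,\delta$ with the following property. Suppose that in a triangular presentation $|w|\geq\kappa\Area(w)$ for all words $w$ that represent the identity and have area at most $N_0$. Then, $\Area(w)\leq C|w|$ for all words $w$ that represent the identity, and the Cayley graph is $\delta$-hyperbolic.
\end{fact}

\begin{defn}
A triangular presentation is \emph{$(\beta,N)$-sparse} if $|\gen(T)|\geq\beta|T|$ for every family $T$ of at most $N$ of its relators.
\end{defn}

\begin{prop}\label{prop:sparse}
For every $\beta>3/2$ there are $N,\delta\geq1$ such that every $(\beta,N)$-sparse presentation defines a non-trivial group whose Cayley graph is $\delta$-hyperbolic.
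\end{prop}

\begin{proof}
Apply Fact \ref{fact:local_global} with $\kappa=2\beta-3$. Let $M=\lceil2\beta/\kappa\rceil$ and $N=\max\{N_0,M+3C\}$, and let $\langle U|\cR\rangle$ be $(\beta,N)$-sparse.

We count edges by sorting the relators according to their multiplicity, as Ollivier does in \cite{Oll05}. Let $D$ be a van Kampen diagram for a word $w$ with $\Area(w)$ faces. Two distinct faces with the same relator cannot share an edge that occupies the same position in both. Otherwise, deleting this edge leaves a face with a freely trivial label, and $w$ has smaller area. Given $B\subseteq U$, call a relator \emph{internal} if all its generators are in $B$, and \emph{external} otherwise. Let $f$ be the number of faces of $D$ with an external relator, and let $T_j$ be the family of external relators that label at least $j$ faces. Then $\sum_{j\geq1}|T_j|=f$, and each generator in $\gen(T_j)$ labels at least $j$ edges. Hence,
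\begin{equation}\label{eq:layers}
\#\{\text{edges of $D$ with label outside $B$}\}\ \geq\ \sum_{j\geq1}|\gen(T_j)\setminus B|.
\end{equation}

Take $B=\emptyset$ and assume that $f=\Area(w)\leq N$. The diagram has $(3f+|w|)/2$ edges, and by \eqref{eq:layers} it has at least $\beta f$ edges. So $|w|\geq\kappa\Area(w)$, and the conclusions of Fact \ref{fact:local_global} hold.

It remains to find a non-trivial element. Let $e(B)$ be the number of relators internal to $B$, and let $\varphi(B)=|B|-\frac32e(B)$. If $1\leq|B|\leq N$, then $e(B)\leq|B|/\beta$, since otherwise $\lfloor|B|/\beta\rfloor+1\leq N$ internal relators violate sparsity. Thus $\varphi(B)\geq|B|/M$. Among the sets with $1\leq|B|\leq N$ that minimize $\varphi$, choose a largest one. Comparing with a singleton gives $\varphi(B)\leq1$, so $|B|\leq M$. If $T$ is a non-empty family of at most $C$ external relators, then $B\cup\gen(T)$ is larger than $B$ and has size at most $N$. Therefore $\varphi(B\cup\gen(T))>\varphi(B)$, which implies
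\begin{equation}\label{eq:closed}
|\gen(T)\setminus B|>\tfrac32|T|.
\end{equation}

Since $e(B)<|B|$, some $u\in B$ is non-trivial in the group presented by $B$ and its internal relators. Suppose that $u$ is trivial in $\langle U|\cR\rangle$. A minimal diagram for $u$ has at most $C$ faces, of which $f\geq1$ are external. An edge with label outside $B$ has external faces on both of its sides, so there are at most $\frac32f$ such edges. This contradicts \eqref{eq:layers} and \eqref{eq:closed}.
\end{proof}

\section{\textbf{Structural properties of random triangular presentations}}\label{sec:random}

Fix $1/3<d<1/2$ and let $\Gamma=\langle S|R\rangle\sim\cM(n,d)$. Let $\cW$ be the set of cyclically reduced words of length $3$, so $n^3\leq|\cW|\leq8n^3$. We regard $R$ as a subset of $\cW$. Any $q$ given distinct words all belong to $R$ with probability at most $p^q$, where $p=m/n^3$.

\begin{claim}[The upper bound]\label{claim:upper}
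A.a.s., $\rank(\Gamma)\leq33n^{2-3d}$.
\end{claim}

\begin{proof}
Start with a fixed set $A\subseteq S$ of size $a_0=\lceil32n^2/m\rceil+1$, and read an infinite sequence of independent uniform words from $\cW$, the first $m$ of which are the relators. Whenever a word $xyz$ with $x,y\in A$ and $z\in S\setminus A$ appears, add $z$ to $A$. If $A$ becomes $S$ within $m$ words, then the initial set generates $\Gamma$.

The time until $A=S$ is a sum of independent geometric variables, with success probabilities $a^2(n-a)/|\cW|$ for $a_0\leq a<n$. Their means are at most $16n^2/a^2$ for $a\leq n/2$, and at most $32n/(n-a)$ for $a>n/2$. So the total mean is at most $16n^2/(a_0-1)+O(n\log n)\leq m/2+o(m)$. The variance is $O(n^4/a_0^3+n^2)=o(m^2)$, because $a_0\to\infty$. The claim follows from Chebyshev's inequality.
\end{proof}

\subsection*{Killing generators}
Fix $\beta$ with $3/2<\beta<3-3d$, and let $N$ and $\delta$ be given by Proposition \ref{prop:sparse}. These constants depend only on $d$, and $n^\beta p\to0$.

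Let $A\subseteq S$ and $\Gamma_A=\Gamma/\ncl{A}$. The \emph{type} of a word in $\cW$ is the number of its positions occupied by letters of $A^{\pm1}$. Let $G_A$ be the multigraph on $S\setminus A$ with one edge for each relator of type $1$, joining the generators in its other two positions.

\begin{defn}
An \emph{obstruction} for $A$ is a set of relators of one of the following forms.
\begin{itemize}
\item[(O1)] A single relator of type $2$.
\item[(O2)] The edges of a cycle in $G_A$. Loops and pairs of parallel edges count as cycles.
\item[(O3)] A set $T$ of $k$ relators of type $0$, where $1\leq k\leq N$, together with the edges of a forest in $G_A$ that contains $\gen(T)$ and has fewer than $\beta k$ components.
\end{itemize}
The set $A$ is \emph{clean} if $A\neq S$ and $A$ has no obstruction.
\end{defn}

\begin{claim}\label{claim:clean}
If $A$ is clean, then $\Gamma_A$ is non-trivial, and its Cayley graph with respect to some subset of $S$ is $\delta$-hyperbolic.
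\end{claim}

\begin{proof}
In $\Gamma_A$ the relators of type $3$ are vacuous, and there are none of type $2$. An edge $xy$ of $G_A$ says that $x=y^{\pm1}$. As $G_A$ is a forest, Tietze transformations remove all these relators and leave one generator from each component. The relators of type $0$ become words of length $3$ in the remaining generators. There is no obstruction (O3), so this presentation is $(\beta,N)$-sparse, and Proposition \ref{prop:sparse} applies.
\end{proof}

We will enlarge $A$ adaptively, removing obstructions as they appear.

\begin{defn}
A \emph{history} is a sequence $\emptyset=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_t\subseteq S$ in which each step is either free or forced. A \emph{free} step adds one arbitrary generator. A \emph{forced} step adds all the generators of an obstruction for the current set.

We impose one rule. Number the generators in the order of their entry, breaking ties by a fixed order on $S$. The \emph{pointer} of a relator of type $2$ is the larger of the numbers of its two letters in the current set. A forced step of the form (O1) must use a relator with the least possible pointer.
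\end{defn}

The pointers used along a history are non-decreasing. Indeed, a relator that has type $2$ at some time either already had type $2$ at the previous step (O1), or its pointer refers to a generator that had not yet entered.

The next count is similar to the lower bound for contagious sets in bootstrap percolation \cite{FKR17}. Let
\[
\theta=\frac1{20000},\qquad v=\Big\lfloor\frac{\theta n^2}{m}\Big\rfloor,\qquad s=\Big\lfloor\frac{v}{\ln n}\Big\rfloor .
\]
Note that $vnp\leq\theta$, that $v\to\infty$, and that $v<n$.

\begin{claim}[Histories stay small]\label{claim:history}
A.a.s., every history with at most $s$ free steps ends in a set of size at most $v$.
\end{claim}

\begin{proof}
Give a step from $A$ to $A'$ the weight $40^{|A'\setminus A|}p^q$, where $q$ is the number of relators in its obstruction, and $q=0$ for a free step. Fix $A$ with $|A|\leq v$. We first sum the weights of all potential steps from $A$, allowing the obstructions to consist of arbitrary words of $\cW$. Three given generators form at most $3!\cdot2^3=48$ words.
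\begin{itemize}
\item The free steps have total weight at most $40n$.
\item The steps (O1) with a given pointer have total weight at most $40\cdot48vnp\leq1920\theta<1$.
\item For a cycle of length $j$, there are at most $n^j$ choices of vertices and $(48v)^j$ choices of edges. So the steps (O2) have total weight at most $\sum_{j\geq1}(1920\theta)^j<1/2$.
\item Consider (O3) with a forest that has $b<\beta k$ components and $j$ edges, hence $b+j$ vertices. There are at most $4^{b+j}$ shapes for the forest, $n^{b+j}$ choices of its vertices, $(48v)^j$ choices of its edges, and $(2(b+j))^{3k}$ choices of $T$. So the steps (O3) have total weight at most
\[
\sum_{k=1}^N\ \sum_{b<\beta k}(160n)^bp^k\sum_{j\geq0}(2(b+j))^{3k}(7680\theta)^j=O(n^\beta p)=o(1).
\]
\end{itemize}
For large $n$, the last two forms together have weight at most $1$.

Suppose that some history violates the claim, and stop it at the first $t$ with $|A_t|>v$. Then $t\leq v+1$. Its \emph{pattern} records which steps are free, which are of the form (O1), and the pointers of the latter. The pointers form a non-decreasing sequence in $\{1,\dots,v\}$, so there are at most $3^{v+2}\cdot4^v$ patterns. Summing over the steps from the last to the first, the potential histories with a given pattern have total weight at most $(40n)^s$, where the weight of a history is the product of the weights of its steps.

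The obstructions of different steps are disjoint, since a relator used in step $i$ has all its generators in $A_i$ but not all of them in $A_{i-1}$. As $|A_t|>v$, the probability that all the words of a potential history belong to $R$ is at most $40^{-v}$ times its weight. The claim therefore fails with probability at most
\[
9\cdot12^v\cdot(40n)^s\cdot40^{-v}\ \leq\ 9\cdot40^s\cdot(12e/40)^v .
\]
This tends to $0$, because $12e<40$ and $s=o(v)$.
\end{proof}

\begin{cor}\label{cor:extend}
A.a.s., every history with at most $s$ free steps can be extended by forced steps to one that ends in a clean set.
\end{cor}

\begin{proof}
Take forced steps for as long as there is an obstruction. The final set has size at most $v<n$.
\end{proof}

\section{\textbf{Nielsen reduction with logarithmic loss}}\label{sec:nielsen}

In this section $X$ is a $1$-hyperbolic geodesic space, and all actions on $X$ are isometric. They are not assumed to be faithful or proper.

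\subsection{Locally small chains are quasiconvex}
A \emph{chain} is a sequence $x_0,\dots,x_k$ in $X$ with $|x_i-x_{i+1}|\leq1$ for all $i$.

\begin{lem}\label{lem:chain}
Let $V\geq1$ and $Q\geq7+\log_2(V+1)$. Let $x_0,\dots,x_k$ be a chain, and assume that every closed ball of radius $4Q$ contains at most $V$ points of the set $Z=\{x_0,\dots,x_k\}$. Then, every point of every geodesic $[x_0,x_k]$ is within distance $Q$ of $Z$.
\end{lem}

\begin{proof}
Base all Gromov products at $x_0$, and call $|x|=|x-x_0|$ the height of $x$. Say that a point is \emph{deep} if it lies on a geodesic from $x_0$ to a point of $Z$, and its distance from $Z$ is larger than $Q$. Assume that deep points exist. Their heights are bounded, so there is a deep point $y\in[x_0,x_a]$ such that all deep points have height less than $h+1$, where $h=|y|>Q$.

We have $(x_a|x_a)\geq h$ and $(x_0|x_a)=0$. Let $b\geq1$ be the least index such that $(x_i|x_a)\geq h$ for all $b\leq i\leq a$. Since $(x_{b-1}|x_a)<h$,
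\begin{equation}\label{eq:exit}
(x_b|x_a)<h+1.
\end{equation}
Let $b\leq i\leq a$. As $(x_a|y)=h$, we have $(x_i|y)\geq h-1$, and thus
\begin{equation}\label{eq:height}
Q<|x_i-y|\leq|x_i|-h+2.
\end{equation}
We claim that there is $z_i\in Z$ with
\begin{equation}\label{eq:representative}
|z_i-y|\leq4Q\qquad\text{and}\qquad(z_i|x_i)\geq h+Q-2 .
\end{equation}
If $|x_i|\leq h+2Q$, then $z_i=x_i$ works by \eqref{eq:height}. Otherwise, let $y_i$ be the point of height $h+2Q$ on $[x_0,x_i]$. It is not deep, so some $z_i\in Z$ is within $Q$ of it, and $(z_i|x_i)\geq(y_i|x_i)-Q=h+Q$. Also $(y_i|y)\geq h-2$, so $|y_i-y|\leq2Q+4$ and $|z_i-y|\leq3Q+4\leq4Q$.

For $b\leq i<a$, \eqref{eq:height} gives $(x_i|x_{i+1})\geq|x_i|-1\geq h+Q-3$. Applying Fact \ref{fact:hyp}(1) to $z_i,x_i,x_{i+1},z_{i+1}$, we get $(z_i|z_{i+1})\geq h+Q-5$. By \eqref{eq:representative}, the sequence $z_b,\dots,z_a$ takes at most $V$ values. Erase its loops, and add $x_b$ at the beginning and $x_a$ at the end. The resulting sequence has at most $V+1$ steps, and consecutive terms have product at least $h+Q-5$. Hence,
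\[
(x_b|x_a)\geq h+Q-5-\lceil\log_2(V+1)\rceil\geq h+1,
\]
contradicting \eqref{eq:exit}.
\end{proof}

\subsection{Carriers}
Fix $r\geq1$, and set
\begin{equation}\label{eq:Q}
Q=Q(r)=2\lceil\log_2r\rceil+20 .
\end{equation}
Then $Q\geq7+\log_2(48rQ+1)$, so Lemma \ref{lem:chain} applies with $V=48rQ$.

\begin{defn}
Let $P$ be a finitely generated free group acting on $X$. A \emph{carrier} for $P$ is a simplicial tree $T$ on which $P$ acts freely with finite quotient, together with an equivariant map $f\colon T\to X$ that sends each edge at constant speed onto a geodesic, possibly a single point. The length of an edge is the length of this geodesic. The \emph{length} of the carrier is the sum of the lengths of the edges of $T/P$.
\end{defn}

Subdividing edges does not change the length of a carrier. Deleting vertices of valence $1$, and suppressing vertices of valence $2$ and straightening, do not increase it.

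\begin{cor}\label{cor:quasiconvex}
Assume that each element of $P$ either acts trivially on $X$ or moves every point by more than $8Q$. Let $f\colon T\to X$ be a carrier for $P$ with at most $3r-2$ orbits of edges, all of length at most $16Q$. Subdivide each edge into $16Q$ equal parts, and let $Z$ be the image of the resulting vertex set. Then:
\begin{enumerate}
\item Every closed ball of radius $4Q$ contains at most $48rQ$ points of $Z$.
\item Any two points of $Z$ are joined by a chain in $Z$.
\item Every geodesic between the ends of a chain in $Z$ lies within distance $Q$ of the chain.
\end{enumerate}
\end{cor}

\begin{proof}
The set $Z$ is a union of at most $16Q(3r-2)+1\leq48rQ$ orbits, and a ball of radius $4Q$ contains at most one point of each. Edge paths in $T$ map to chains. The last clause is Lemma \ref{lem:chain}.
\end{proof}

Call an element $g$ of a group acting on $X$ \emph{short} if $g\neq1$ and $|x-gx|\leq8Q$ for some $x\in X$. In particular, the non-trivial elements of the kernel of the action are short.

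\begin{thm}\label{thm:nielsen}
Let $F$ be a free group of rank at most $r$ which acts on $X$ and contains a short element. Then, $F$ has a free factor $P$, of some rank $k\geq1$, that contains a short element and has a carrier with at most $3k-2$ orbits of edges, all of length at most $16Q$.
\end{thm}

\begin{proof}
Let $P$ be a free factor of least rank $k$ among those that contain a short element. Choose a carrier $f\colon T\to X$ for $P$ whose length is within $1$ of the infimum. We may assume that $T/P$ has no vertex of valence $1$ and has at most $3k-2$ edges. Call an edge \emph{long} if its length exceeds $16Q$, and assume by contradiction that a long edge exists. When measuring distances, we identify points of $T$ with their images in $X$.

A \emph{cluster} is a component of the forest obtained from $T$ by deleting the interiors of the long edges. The image of a cluster in $T/P$ is a proper connected subgraph. As $T/P$ has no vertex of valence $1$, the stabilizer of the cluster is a free factor of $P$ of rank less than $k$. It is a free factor of $F$ as well, so
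\begin{equation}\label{eq:no_short}
\text{the stabilizer of a cluster contains no short element.}
\end{equation}
Thus Corollary \ref{cor:quasiconvex} applies to each cluster, viewed as a carrier for its stabilizer.

Cut every long edge at its midpoint into two \emph{legs}. We write a leg as $[v,w]$, where $v$ lies in a cluster and $w$ is the midpoint, and say that it is attached to this cluster. Note that $|v-w|>8Q$.

Let $[v,w]$ be a leg, and let $y\in T$ be joined to $v$ by a path that avoids the interiors of all translates of $[v,w]$. Make the points of the orbit of $y$ into vertices, and replace each $g[v,w]$ by an edge from $gy$ to $gw$. The result is again a tree, because $v$ and $y$ lie in the same component of the forest that remains when these legs are removed. So we obtain another carrier for $P$, and by the choice of $T$,
\begin{equation}\label{eq:slide}
|y-w|\geq|v-w|-1 .
\end{equation}

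\begin{claim}\label{claim:legs}
If $[v,w]$ and $[v',w']$ are distinct legs attached to the same cluster, then $(w|w')_v\leq2Q+12$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:legs}]
Let $Z$ be the set given by Corollary \ref{cor:quasiconvex} for this cluster. It contains $v$ and $v'$. Let $t=(w|v')_v$, and let $x$ be the point at distance $t$ from $v$ on a geodesic $[v,v']$ of $X$. Then $(w|x)_v\geq t-1$, so $|w-x|\leq|w-v|-t+2$. The point $x$ is within $Q$ of some $y\in Z$, and \eqref{eq:slide} gives $t\leq Q+3$. By symmetry,
\[
(w|v')_v\leq Q+3\qquad\text{and}\qquad(w'|v)_{v'}\leq Q+3 .
\]
Suppose that $(w|w')_v>2Q+12$. The four point inequality at $v$ gives $(w'|v')_v\leq Q+4$, and hence
\[
|v-v'|=(w'|v')_v+(w'|v)_{v'}\leq2Q+7 .
\]
Let $u$ be the point of the leg $[v,w]$ at distance $2Q+11$ from $v$. All points of a geodesic $[w,w']$ are farther than $2Q+12$ from $v$, so $u$ is within $1$ of a point of $[v,w']$. That point is at distance at least $3$ from $[v,v']$, so it is within $1$ of a point $y$ of the leg $[v',w']$. Thus $|u-y|\leq2$.

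If the two legs lie in different orbits, then \eqref{eq:slide} applies to $y$. But $|y-w|\leq|v-w|-2Q-9$, a contradiction. Otherwise $[v',w']=g[v,w]$ for some $g\neq1$. Then $gv=v'$, so $g$ stabilizes the cluster. The points $y$ and $gu$ both lie on $[v',w']$, and their distances from $v'$ differ by at most $|v-v'|+|u-y|\leq2Q+9$. So $|u-gu|\leq2Q+11\leq8Q$, contradicting \eqref{eq:no_short}.
\end{proof}

For two such legs, the claim and the inequality $|v-w'|\geq|v'-w'|-1$ from \eqref{eq:slide} give
\begin{equation}\label{eq:two_legs}
\begin{split}
(v|w')_w&=|v-w|-(w|w')_v>6Q-12>2,\\
|w-w'|&=|w-v|+|v-w'|-2(w|w')_v>12Q-25 .
\end{split}
\end{equation}

Now let $g\in P$ be short. By \eqref{eq:no_short}, its axis in $T$ is not contained in a cluster, and so it crosses long edges. Let $(w_i)_{i\in\mathbb Z}$ be their midpoints, in order along the axis. Consecutive midpoints are the ends of distinct legs attached to one cluster. Let $v^-$ and $v^+$ be the ends of the long edge through $w_i$, on the sides of $w_{i-1}$ and $w_{i+1}$ respectively. Then $(v^-|v^+)_{w_i}=0$, while $(v^-|w_{i-1})_{w_i}$ and $(v^+|w_{i+1})_{w_i}$ exceed $2$ by \eqref{eq:two_legs}. Fact \ref{fact:hyp}(1), applied to $v^-,w_{i-1},w_{i+1},v^+$, shows that $(w_{i-1}|w_{i+1})_{w_i}\leq2$.

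The element $g$ shifts the sequence $(w_i)$ by at least one place. By Fact \ref{fact:hyp}(2) and \eqref{eq:two_legs}, for all $j\geq1$ and $x\in X$,
\[
j(12Q-31)\leq|w_0-g^jw_0|\leq2|w_0-x|+j|x-gx| .
\]
Letting $j\to\infty$ gives $|x-gx|\geq12Q-31>8Q$ for all $x$. This contradicts the choice of $g$, so there is no long edge.
\end{proof}

\section{\textbf{The lower bound on the rank}}\label{sec:lower}

We keep the notation of Section \ref{sec:random}, and let $Q=Q(n)$ be as in \eqref{eq:Q}. We use the following fact only to know that no finite index subgroup of $\Gamma$ maps onto $\mathbb Z$.

\begin{fact}[\cite{Zuk03,KK13}]\label{fact:T}
If $d>1/3$, then $\Gamma\sim\cM(n,d)$ a.a.s.\ has property (T).
\end{fact}

\begin{claim}\label{claim:step}
Assume that $\Gamma$ has property (T). Let $A$ be clean, and let $H\leq\Gamma_A$ be a finite index subgroup generated by $j$ elements, where $1\leq j\leq n$. Then, there are $1\leq k\leq j$ and $B\subseteq S$ with $|B|\leq51\delta Qk$, such that the image of $H$ in $\Gamma_{A\cup B}$ is generated by $j-k$ elements.
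\end{claim}

\begin{proof}
Let $X$ be the $\delta$-hyperbolic Cayley graph of $\Gamma_A$ from Claim \ref{claim:clean}. Let $F$ be a free group of rank $j$, acting on $X$ through a surjection $\rho\colon F\to H$. As $H$ has finite abelianization, $\rho$ is not injective. So Theorem \ref{thm:nielsen}, applied to the rescaled metric, gives a free factor $P$ of rank $k\geq1$ and a carrier $f\colon T\to X$ for $P$. It has fewer than $3k$ orbits of edges, each of length at most $16\delta Q$.

Move the images of the vertices of $T$, equivariantly, to nearest vertices of $X$. For each orbit of edges $uu'$ of $T$, the element $f(u)^{-1}f(u')\in\Gamma_A$ is then represented by a word in $S^{\pm1}$ of length at most $17\delta Q$. Let $B$ be the set of generators occurring in these words. For a vertex $u$ of $T$ and $g\in P$, following the path from $u$ to $gu$ shows that $f(u)^{-1}\rho(g)f(u)\in\langle B\rangle$. Hence $\rho(P)$ is trivial in $\Gamma_{A\cup B}$, and the image of $H$ is generated by the image of a complementary free factor, which has rank $j-k$.
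\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
The upper bound is Claim \ref{claim:upper}. For the lower bound, assume that the conclusions of Corollary \ref{cor:extend} and Fact \ref{fact:T} hold. Suppose that $\Gamma$ has a finite index subgroup $H$ generated by $r\leq cn^{2-3d}/\log^2n$ elements. Recall that $s=\Theta(n^{2-3d}/\log n)$ and $Q=O(\log n)$. So, if $c=c(d)$ is small enough and $n$ is large, then $r\leq n$ and
\begin{equation}\label{eq:budget}
51\delta Qr+(5\delta+1)\log_2(2n+1)\leq s .
\end{equation}

We maintain a history that ends in a clean set $A$ and has at most $51\delta Q(r-j)$ free steps, such that the image of $H$ in $\Gamma_A$ is generated by $j$ elements. To begin, take $j=r$ and apply Corollary \ref{cor:extend} to the empty history. While $j\geq1$, apply Claim \ref{claim:step}, add the elements of $B\setminus A$ by free steps, and extend the history to a clean set. The extension exists by \eqref{eq:budget} and Corollary \ref{cor:extend}. This replaces $j$ by $j-k$.

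When $j=0$, the image of $H$ is trivial, so $\Gamma_A$ is finite. By Fact \ref{fact:hyp}(3), any two vertices of its Cayley graph are within distance $5\delta+1$, and thus $|\Gamma_A|\leq(2n+1)^{5\delta+1}$. Every strict inclusion of subgroups at least doubles the order, so $\Gamma_A$ is generated by at most $(5\delta+1)\log_2(2n+1)$ elements of $S\setminus A$. Add these by free steps. By \eqref{eq:budget}, the history can again be extended to a clean set $A'$. Now $\Gamma_{A'}$ is trivial, which contradicts Claim \ref{claim:clean}.
\end{proof}

\section{\textbf{The large displacement regime}}\label{sec:free}

We need two criteria for recognizing free groups.

\begin{fact}[Manning {\cite[Theorem 4.6]{Man05}}]\label{fact:bottleneck}
A geodesic space is quasi-isometric to a simplicial tree if there is $\Delta$ with the following property: any two points $x,y$ have a midpoint such that every path from $x$ to $y$ passes within $\Delta$ of it.
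\end{fact}

\begin{fact}[{\cite[Chapter 7]{GH90}} and \cite{Sta68}]\label{fact:quasi_tree}
A finitely generated torsion-free group that is quasi-isometric to a tree is free.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Rescale the space $X$ so that $\delta=1$, and let $Q=Q(r)$. The hypothesis says that $G$ has no short elements. Let $H\leq G$ have rank $r_0\leq r$, and let $\rho\colon F\to H$ be a surjection from a free group of rank $r_0$. Assume by contradiction that $\rho$ is not injective. The short elements of $F$ are exactly the non-trivial elements of $\ker\rho$. So Theorem \ref{thm:nielsen} gives a free factor $P$ of rank $k$ on which $\rho$ is not injective, and a carrier for $P$ to which Corollary \ref{cor:quasiconvex} applies. Let $Z$ be the resulting set.

We show that $\rho(P)$ is free. Let $\cZ$ be the graph on $Z$ in which two points are adjacent if their distance in $X$ is at most $1$. By Corollary \ref{cor:quasiconvex}, $\cZ$ is connected and locally finite. The group $\rho(P)$ acts freely on its vertices with finitely many orbits, and so is quasi-isometric to $\cZ$.

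The pairs of points of $Z$ at distance at most $2Q+1$ in $X$ fall into finitely many orbits, so their distances in $\cZ$ are bounded. Since geodesics of $X$ between points of $Z$ stay within $Q$ of $Z$, it follows that the inclusion of $Z$, with the metric of $\cZ$, into $X$ is a quasi-isometric embedding. Let $x,y\in Z$. By the stability of quasi-geodesics \cite[III.H.1.7]{BH99}, the midpoint of a geodesic of $\cZ$ from $x$ to $y$ is uniformly close to a point of a geodesic $[x,y]$ of $X$. Every edge path of $\cZ$ from $x$ to $y$ is a chain, and passes within $Q$ of that point by Corollary \ref{cor:quasiconvex}(3). So it passes uniformly close to the midpoint, in $X$ and therefore in $\cZ$. By Fact \ref{fact:bottleneck}, $\cZ$ is quasi-isometric to a tree. The group $G$ is torsion-free by Fact \ref{fact:hyp}(3), so $\rho(P)$ is free by Fact \ref{fact:quasi_tree}.

Free groups of finite rank are Hopfian and $\rho$ is not injective on $P$, so $\rho(P)$ has rank less than $k$. Together with the image of a complementary free factor, this gives a generating set of $H$ with fewer than $r_0$ elements, a contradiction. Hence $\rho$ is injective and $H$ is free.
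\end{proof}

\begin{thebibliography}{FKR17}

\bibitem[A\L\'S15]{ALS15} S. Antoniuk, T. \L uczak and J. \'Swi\k{a}tkowski, \emph{Random triangular groups at density $1/3$}, Compos. Math. \textbf{151} (2015).

\bibitem[Arz06]{Arz06} G. N. Arzhantseva, \emph{A dichotomy for finitely generated subgroups of word hyperbolic groups}, Contemp. Math. \textbf{394} (2006).

\bibitem[AO96]{AO96} G. N. Arzhantseva and A. Yu. Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes \textbf{59} (1996).

\bibitem[AD23]{AD23} G. Avramidi and T. Delzant, \emph{Group rings and hyperbolic geometry}, preprint (2023).

\bibitem[Bel13]{Bel13} M. Belolipetsky, \emph{On $2$-systoles of hyperbolic $3$-manifolds}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[BD20]{BD20} M. Belolipetsky and C. D\'oria, \emph{Free subgroups of $3$-manifold groups}, Groups Geom. Dyn. \textbf{14} (2020).

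\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BS94]{BS94} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994).

\bibitem[FKR17]{FKR17} U. Feige, M. Krivelevich and D. Reichman, \emph{Contagious sets in random graphs}, Ann. Appl. Probab. \textbf{27} (2017).

\bibitem[GH90]{GH90} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem[Gro87]{Gro87} M. Gromov, \emph{Hyperbolic groups}, Essays in group theory, Springer, 1987.

\bibitem[Gro93]{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol. 2, Cambridge Univ. Press, 1993.

\bibitem[Gro09]{Gro09} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles}, Geom. Funct. Anal. \textbf{19} (2009).

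\bibitem[KS08]{KS08} I. Kapovich and P. Schupp, \emph{On group-theoretic models of randomness and genericity}, Groups Geom. Dyn. \textbf{2} (2008).

\bibitem[KW03]{KW03} I. Kapovich and R. Weidmann, \emph{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata \textbf{98} (2003).

\bibitem[KK13]{KK13} M. Kotowski and M. Kotowski, \emph{Random groups and property (T): \.Zuk's theorem revisited}, J. Lond. Math. Soc. \textbf{88} (2013).

\bibitem[Man05]{Man05} J. F. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. \textbf{9} (2005).

\bibitem[Oll05]{Oll05} Y. Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos \textbf{10}, 2005.

\bibitem[Pap96]{Pap96} P. Papasoglu, \emph{An algorithm detecting hyperbolicity}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. \textbf{25} (1996).

\bibitem[Sou08]{Sou08} J. Souto, \emph{The rank of the fundamental group of certain hyperbolic $3$-manifolds fibering over the circle}, Geom. Topol. Monogr. \textbf{14} (2008).

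\bibitem[Sta68]{Sta68} J. R. Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. \textbf{88} (1968).

\bibitem[Tsa22]{Tsa22} T.-H. Tsai, \emph{Density of random subsets and applications to group theory}, J. Comb. Algebra \textbf{6} (2022), arXiv:2104.09192.

\bibitem[Tsa23]{Tsa23} T.-H. Tsai, \emph{Freiheitssatz and phase transition for the density model of random groups}, Math. Z. \textbf{303} (2023), arXiv:2111.08958.

\bibitem[Whi02]{Whi02} M. E. White, \emph{Injectivity radius and fundamental groups of hyperbolic $3$-manifolds}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[\.Zuk03]{Zuk03} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. \textbf{13} (2003).

\end{thebibliography}

\end{document}
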